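\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\theoremstyle{plain}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[teo]{Definition}
\newtheorem{rem}[teo]{Remark}

\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\Xt}{\widetilde X}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{Demazure roots of spherical varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For an arbitrary spherical $G$-variety $X$, we decompose the $G$-module
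$H^0(X,T_X)$ in terms of the combinatorial invariants of $X$. The result
contains the computations of M.~Demazure for toric varieties and for flag
varieties.

We deduce a description of the Lie algebra of $\Aut(X)$, as a $G$-module,
for every complete spherical variety. We also determine the root subgroups of
every affine spherical variety, which solves a problem of I.~Arzhantsev and
R.~Avdeev.
\end{abstract}

\tableofcontents

\section*{Introduction}

Let $X$ be a complete normal complex variety and let $T_X$ be its sheaf of
derivations, so that $H^0(X,T_X)$ is the Lie algebra of $\Aut(X)$.
M.~Demazure computed this space for two families. If $X$ is toric, it is the
sum of the Lie algebra of the torus and of one line for each \emph{root},
that is, for each character whose polar divisor is a single reduced prime
divisor \cite{De70}. If $X$ is a flag variety of a simple group, it is the
Lie algebra of that group, with three kinds of exceptions \cite{De77}.

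Let $G$ be a connected reductive group over $\C$, with a Borel subgroup $B$.
A normal $G$-variety is spherical if it has an open $B$-orbit. Toric and flag
varieties are spherical, and one would like a common generalisation of the
two results. F.~Bien and M.~Brion studied the vector fields of smooth complete
toroidal varieties \cite{BB96}. The automorphism groups of wonderful
varieties were determined by M.~Brion and G.~Pezzini \cite{Br07,Pe09}, and
further toroidal cases are treated in \cite{Pe18}. In all these works, a
$B$-stable prime divisor containing a $G$-orbit is assumed to be $G$-stable.
Without this assumption the answer was known for particular families, such as
the smooth horospherical and symmetric varieties of Picard number one
\cite{Pa09,Ru10}.

For affine spherical varieties, I.~Arzhantsev and R.~Avdeev \cite{AA22} raised
the problem of describing the $B$-root subgroups, {\it i.e.} the additive group
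actions normalised by $B$. R.~Avdeev and V.~Zhgoon \cite{AZ22,AZ23} analysed
them by means of the local structure theorem. They showed that every
$G$-stable prime divisor is moved by one of them and restricted the other
divisors that can be moved. They also obtained more precise results for
horospherical varieties.

Here we compute $H^0(X,T_X)$ for all spherical varieties. We need some
notation. Fix a maximal torus $T\subset B$, with set of simple roots $\Delta$.
We write $\lambda_\alpha=\la\lambda,\alpha^\vee\ra$, and $V(\lambda)$ is the
simple module of highest weight $\lambda$. Let $X$ be spherical. We denote by
$\Lambda$ the lattice of weights $\mu$ of the rational $B$-eigenfunctions
$f_\mu$ and we put $N=\operatorname{Hom}(\Lambda,\C)$. Let $\cB$ be the finite
set of $B$-stable prime divisors. Each $D\in\cB$ defines $\rho(D)\in N$, whose
value $\la D,\mu\ra$ at $\mu$ is the order of $f_\mu$ along $D$. The members
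of $\cB$ that are not $G$-stable are the colors. A simple root $\alpha$
\emph{moves} $D$ if $D$ is not stable under the minimal parabolic subgroup
$P_\alpha$. Let $\Delta^p$ be the set of simple roots that move no color, let
$P\supset B$ be the corresponding parabolic subgroup and let $P^-$ be its
opposite. Finally let $\Sigma\subset\Lambda$ be the set of spherical roots.
For a dominant weight $\lambda$ we put
$$\Sigma_\lambda=\{\sigma\in\Sigma\ :\ \lambda_\alpha=0
\textrm{ for all }\alpha\in\supp\sigma\}.$$

\begin{defi}\label{root}
(i) A divisor $D\in\cB$ is of \emph{toric type} if it is $G$-stable or is
moved by a simple root belonging to $\Sigma$. We then put $\gamma_D=0$.

(ii) A color $D$ is of \emph{linear type} if it is moved by exactly one simple
root $\alpha$, if $\alpha,2\alpha\notin\Sigma$, and if the connected component
of $\alpha$ in $\Delta^p\cup\{\alpha\}$ is either of type $A_m$ ($m\geq1$)
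with $\alpha$ at one end, or of type $C_m$ ($m\geq 2$) with $\alpha$ at the
short end. We then let $\gamma_D$ be the highest root of this component.

(iii) Let $D$ be of toric or linear type. A \emph{root of $X$ attached to $D$}
is an element $\mu\in\Lambda$ such that
\begin{itemize}
\item[(R1)] $\la D,\mu\ra=-1$, and $\la D',\mu\ra\geq0$ for all other
$D'\in\cB$;
\item[(R2)] the weight $\widehat\mu=\mu+\gamma_D$ is dominant;
\item[(R3)] if $D$ is of toric type, then $\la D,\sigma\ra\geq 0$ for all
$\sigma\in\Sigma_\mu$.
\end{itemize}
\end{defi}

\begin{teo}\label{complete}
Let $X$ be a complete spherical variety and let $\mathcal R$ be its set of
roots. There is an isomorphism of $G$-modules
$$\operatorname{Lie}\Aut(X)\ \simeq\ H^0(G/P^-,T_{G/P^-})\ \oplus\
\Sigma^\perp\ \oplus\ \bigoplus_{\mu\in\mathcal R}V(\widehat\mu),$$
where $G$ acts trivially on $\Sigma^\perp\subset N$. A $G$-stable prime
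divisor is stable under $\Aut^0(X)$ if and only if no root is attached to it.
\end{teo}

This is a special case of a formula that needs no completeness. Let $L\supset
T$ be the Levi subgroup of $P$ and let $\Phi^u$ be the set of roots of the
unipotent radical $U_P$. Let $\Gamma\subset\Phi^u$ be the set of highest
weights of the $L$-module $\mathfrak u_P$. For a dominant weight $\lambda$,
let $\Gamma_\lambda$ be the set of $\gamma\in\Gamma$ such that
$\lambda-\gamma\in\Lambda$ and
\begin{itemize}
\item[(V1)] $\la D,\lambda-\gamma\ra\geq0$ for all $D\in\cB$ of toric type;
\item[(V2)] $\gamma-(\lambda_\alpha+1)\alpha\notin\Phi^u\cup\{0\}$ for all
$\alpha\in\Delta\setminus\Delta^p$.
\end{itemize}
We also define a subspace of $N$ by
$$N_\lambda=\begin{cases}
\Sigma_\lambda^\perp&\textrm{if $\lambda\in\Lambda$ and $\la D,\lambda\ra\geq0$
for all $D\in\cB$,}\\
\C\rho(D)&\textrm{if $\lambda$ is a root attached to a divisor $D$ of toric
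type,}\\
0&\textrm{otherwise.}\end{cases}$$
Our main theorem reads as follows.

\begin{teo}\label{main}
For every spherical variety $X$ and every dominant weight $\lambda$, the
multiplicity of $V(\lambda)$ in $H^0(X,T_X)$ is
$\dim N_\lambda+|\Gamma_\lambda|$.
\end{teo}

The two terms correspond to a geometric distinction. A $B$-eigenvector of
$H^0(X,T_X)$ is \emph{vertical} if it kills all the $f_\mu$, and
\emph{horizontal} otherwise. When $X$ is affine, the $B$-root subgroups
correspond to the locally nilpotent $B$-eigenvectors, and we obtain:

\begin{teo}\label{affine}
Let $X$ be an affine spherical variety. The vertical $B$-eigenvectors of
weight $\lambda$ in $H^0(X,T_X)$ are locally nilpotent and, together with $0$,
form a space of dimension $|\Gamma_\lambda|$. A horizontal one is locally
nilpotent if and only if its weight is a root attached to a divisor of toric
type, and all such roots occur.
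\end{teo}

\begin{rem}
These results describe the $G$-module of vector fields. We do not discuss the
Levi decomposition of $\Aut^0(X)$.
\end{rem}

The difficulty lies in the colors. The local structure theorem gives
coordinates adapted to a few colors at a time, and different colors need
different coordinates. We construct vector fields one root at a time. Since
root spaces are lines, it is enough at each step to compare the conditions two
by two (Lemma \ref{glue}), and this comparison takes place in a small Levi
subgroup. The classification of spherical subgroups is not used, apart from
the list of possible spherical roots.

\section{Sections of the tangent sheaf}

This section contains the proof of Theorem \ref{main}. We begin with the known
results on which it rests.

\subsection{Spherical varieties}

We denote by $\cD(\alpha)$ the set of colors moved by $\alpha$ and by $\cC$
the cone $\Q_{\geq0}\Sigma$. The $G$-invariant valuations of $\C(X)$ are
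determined by their restrictions to $\Lambda$, and they form the cone of
linear forms that are non-positive on $\Sigma$. The following facts are due to
D.~Luna, except for the last assertion, which is read off the list of
spherical roots. See \cite{Lu01} and \cite[\S30]{Ti11}.

\begin{prop}\label{luna}
{\rm(i)} Each $\alpha\in\Delta\setminus\Delta^p$ is of one of three types:
\begin{itemize}
\item[$(a)$] $\alpha\in\Sigma$, $\cD(\alpha)=\{D^+,D^-\}$ and
$\rho(D^+)+\rho(D^-)=\alpha^\vee|_\Lambda$;
\item[$(a')$] $2\alpha\in\Sigma$, $\cD(\alpha)=\{D\}$ and
$2\rho(D)=\alpha^\vee|_\Lambda$;
\item[$(b)$] $\Sigma\cap\Q\alpha=\emptyset$, $\cD(\alpha)=\{D\}$ and
$\rho(D)=\alpha^\vee|_\Lambda$.
\end{itemize}

{\rm(ii)} If $\alpha\neq\alpha'$ move a common color, then either both are of
type $(a)$, or both are of type $(b)$. In the second case they are orthogonal
and $\alpha+\alpha'\in\Lambda$.

{\rm(iii)} Let $D$ be of toric type and $\sigma\in\Sigma$. Then $\la
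D,\sigma\ra=1$ if $\sigma$ is a simple root moving $D$, and $\la
D,\sigma\ra\leq0$ otherwise.

{\rm(iv)} The lattice $\Lambda$ is orthogonal to $\Delta^p$. Every
$\sigma\in\Sigma$ is a non-negative combination of simple roots. If
$\sigma_\alpha<0$ for some $\alpha\in\supp\sigma$, then $\sigma=\alpha+\beta$
with $\{\alpha,\beta\}$ of type $G_2$ and $\alpha$ short.
\end{prop}

Two roots of type $(b)$ as in (ii) will be called \emph{partners}. Their
coroots agree on $\Lambda$. Evaluating coroots on $\alpha+\alpha'$ shows that
a root has at most one partner. In the same way, two roots of type $(a)$
moving the same pair of colors are equal. By (iv), a root that is of type
$(a)$ or $(a')$, or that has a partner, is orthogonal to $\Delta^p$.

\begin{teo}[Local structure]\label{lst}
Let $Y$ be a smooth spherical variety and let $Y'$ be the complement of some
of its colors. Let $Q$ be the stabiliser of $Y'$, with Levi subgroup $M\supset
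T$.

{\rm(i)} There is a closed smooth spherical $M$-subvariety $Z\subset Y'$ such
that $U_Q\times Z\to Y'$ is an isomorphism. If $Q=P$, then $[L,L]$ acts
trivially on $Z$.

{\rm(ii)} The lattice of $Z$ is $\Lambda$. Its spherical roots are the
elements of $\Sigma$ supported on the simple roots of $M$.

{\rm(iii)} The $G$-invariant vector fields on the open $G$-orbit form the Lie
algebra of a torus of equivariant automorphisms. Their action on the $f_\mu$
identifies them with $\Sigma^\perp$, and they are tangent to $Z$.
\end{teo}

For (i) see \cite{BLV86} and \cite[\S2]{Kn94}, for (ii) see
\cite[\S3.5]{Lo09}, and for (iii) see \cite{BP87} and \cite[\S5]{Kn96}. The
tangency in (iii) holds because $Z$ is constructed in \cite{Kn94} as a fibre
of the logarithmic derivative $Y'\to\mathfrak g^*$ of an equation of
$Y\setminus Y'$, and this map is invariant under the torus in question.

We shall also need three facts on root systems.

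\begin{lem}\label{roots}
Let $\gamma$ be a positive root and let $\alpha\neq\beta$ be simple roots.

{\rm(i)} If $\gamma-2\alpha$ and $\gamma-\beta$ are roots, then $\supp\gamma$
is doubly laced, $\gamma$ is long, $\gamma_\alpha$ and $\gamma_\beta$ are
positive, and $\alpha\perp\beta$.

{\rm(ii)} If $\gamma+\alpha$ and $\gamma-\alpha$ are roots, then $\gamma$ is
short, and $\gamma+\beta$, $\gamma-\beta$ are not both roots.

{\rm(iii)} If $\gamma$ is dominant for $\supp\gamma$ and $\gamma_\alpha,
\gamma_\beta>0$, then $\supp\gamma$ is of type $A$.
\end{lem}

\begin{proof}
In type $G_2$, (i) and (ii) are checked directly. Otherwise their hypotheses
put us in a doubly laced system, where we give the roots square length $1$ or
$2$. In (i), $\gamma$ ends a string of three roots, so it is long and
$(\gamma,\alpha)=(\gamma,\beta)=1$. If $\alpha+\beta$ were a root, it would
thus equal $\gamma$, which is absurd. In (ii), $\gamma$ and $\alpha$ are short
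and orthogonal. If $\beta$ had the same property, the long roots
$\gamma+\alpha$ and $\gamma+\beta$ would have scalar product
$1+(\alpha,\beta)$. This is an integer, hence equals $1$, and $\alpha-\beta$
would be a root. Assertion (iii) follows from the list of dominant roots.
\end{proof}

\subsection{Vector fields in local charts}

From now on $\lambda$ is a fixed dominant weight, and the $f_\mu$ are chosen
multiplicatively. An \emph{eigenfield} is a rational vector field that is zero
or a $B$-eigenvector, of weight $\lambda$ unless otherwise stated. For
$\cF\subset\cB$, it is \emph{$\cF$-regular} if it has no pole along the
members of $\cF$. As $X$ is normal, the multiplicity to be computed is the
dimension of the space of $\cB$-regular eigenfields.

Remove from $X$ the $G$-orbits of codimension at least two. By the Luna--Vust
theory we may then add finitely many orbits of codimension one, so as to get a
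smooth variety $\Xt$ whose $G$-stable divisors generate the valuation cone.
Thus, for $\tau\in\Lambda$,
\begin{equation}\label{cone}
\tau\in\cC\iff\la D,\tau\ra\leq0\textrm{ for all $G$-stable prime divisors }
D\subset\Xt.
\end{equation}
The added divisors are auxiliary and do not belong to $\cB$.

For $\cF\subset\cB$ put $\Delta_\cF=\{\alpha\in\Delta:\cD(\alpha)\subset\cF\}$,
and let $\Sigma_\cF$ be the set of spherical roots supported on $\Delta_\cF$.
Apply Theorem \ref{lst} to the complement in $\Xt$ of the colors not in $\cF$.
We get an open subset $U_Q\times Z$, where $M$ has simple roots $\Delta_\cF$.
The colors of $Z$ come from the colors moved by $\Delta_\cF$. Removing them
and applying the theorem to $Z$, we get a smaller open subset $U_P\times S$,
where $S$ is a smooth toric variety with character lattice $\Lambda$. We call
it a \emph{chart for $\cF$}. It meets all $G$-stable divisors of $\Xt$ and all
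members of $\cF$ that are not moved by $\Delta_\cF$.

We shall sometimes keep a color of $Z$ in the second step. This is possible as
long as every root of $\Delta_\cF\setminus\Delta^p$ moves one of the removed
colors, and what follows applies to these charts as well.

Let $e_\gamma$ be root vectors. On a chart, let $\partial_\gamma$ be the left
invariant vector field of $U_P$ defined by $e_\gamma$. For $h\in N$, let
$\partial_h$ be the field on $S$ with $\partial_hf_\mu=h(\mu)f_\mu$. Put
$\Gamma(\lambda)=\{\gamma\in\Gamma:\lambda-\gamma\in\Lambda\}$. The next lemma
is the local description used in \cite{AZ22,AZ23}.

\begin{lem}\label{expansion}
In any chart, the eigenfields are the fields
$$\xi=f_\lambda\partial_h+\sum_{\gamma\in\Gamma(\lambda)}
c_\gamma f_{\lambda-\gamma}\partial_\gamma\qquad(h\in N,\ c_\gamma\in\C),$$
the first term being absent if $\lambda\notin\Lambda$. Let $D$ be a $B$-stable
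prime divisor meeting the chart. Then $\xi$ is regular along $D$ if and only
if the following two conditions hold:
\begin{itemize}
\item $\la D,\lambda-\gamma\ra\geq0$ whenever $c_\gamma\neq0$;
\item $h=0$, or $\la D,\lambda\ra\geq0$, or else $\la D,\lambda\ra=-1$ and
$h\in\C^*\rho(D)$.
\end{itemize}
It is then tangent to $D$, except in the last case.
\end{lem}

\begin{proof}
The $U_P$-invariant vector fields on the open $B$-orbit form the $L$-module
$\C[\Lambda]\otimes(N\oplus\mathfrak u_P)$, and we take its highest weight
vectors. The other assertions are checked in monomial coordinates on $S$ along
$D$.
\end{proof}

The \emph{degrees} of $\xi$ are the $\gamma$ with $c_\gamma\neq0$, together
with $0$ if $h\neq0$. We order $\Phi^u\cup\{0\}$ totally, compatibly with the
height. We record three properties of this expansion.

First, $h$ does not depend on the chart, since $\xi f_\mu=h(\mu)f_\lambda
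f_\mu$. We call it the \emph{horizontal part} of $\xi$. For $\gamma\in\Phi^u$,
the $e_{\gamma'}$ with $\gamma'\geq\gamma$ span an ideal of $\mathfrak b$. All
degrees of $\xi$ are at least $\gamma$ exactly when $\xi$ is tangent to the
orbits of the corresponding subgroup. So the smallest degree, which we call
the \emph{leading degree}, does not depend on the chart either.

Second, let $\gamma_0\in\Gamma\cup\{0\}$ with $\lambda-\gamma_0\in\Lambda$, and
let $\cE(\gamma_0)$ be the space of eigenfields with all degrees in
$\gamma_0+\cC$. By \eqref{cone}, $\xi$ lies in $\cE(\gamma_0)$ if and only if
$\xi/f_{\lambda-\gamma_0}$ is regular along, and tangent to, each $G$-stable
divisor of $\Xt$. So this space is independent of the chart. A \emph{symbol of
degree $\gamma_0$} is a non-zero class in the quotient of $\cE(\gamma_0)$ by
the fields with all degrees $>\gamma_0$. Its representatives are called its
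\emph{lifts}. A symbol of degree $0$ is a non-zero $h\in N$. A symbol of
degree $\gamma_0\neq0$ is unique up to a scalar, and we then speak of lifts of
$\gamma_0$.

Third, the product $U_Q\times Z$ gives a decomposition
\begin{equation}\label{split}
\xi=\xi^Z+\xi^U.
\end{equation}
In a chart for $\cF$, the field $\xi^Z$ is the sum of the terms whose degree
is supported on $\Delta_\cF$. The field $\xi$ is regular along a member of
$\cF$ if and only if both components are.

\begin{lem}\label{singular}
Let $\xi$ be an eigenfield and $\alpha\in\Delta$. Then
$\eta=e_{-\alpha}^{\lambda_\alpha+1}\cdot\xi$ is an eigenfield of weight
$\lambda-(\lambda_\alpha+1)\alpha$. It is zero if and only if $\xi$ is
$\cD(\alpha)$-regular.
\end{lem}

\begin{proof}
The first assertion holds in any highest weight $\mathfrak g$-module. If $\xi$
is $\cD(\alpha)$-regular, it belongs to the rational $P_\alpha$-module of
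vector fields on the open $P_\alpha$-orbit, so $\eta=0$. Suppose that $\xi$
has a pole along $D\in\cD(\alpha)$. The field $e_{-\alpha}$ is generically
transverse to $D$, so each Lie derivative increases the order of the pole, and
$\eta\neq0$.
\end{proof}

\begin{defi}
A root $\gamma\in\Gamma(\lambda)$ is \emph{$\cF$-admissible} if (V1) holds for
the divisors of toric type in $\cF$ and (V2) holds for the roots of
$\Delta_\cF\setminus\Delta^p$. Otherwise we say that $\cF$ \emph{excludes}
$\gamma$.
\end{defi}

\begin{lem}\label{necessary}
The leading degree $\gamma$ of a non-zero vertical $\cF$-regular eigenfield
$\xi$ is $\cF$-admissible.
\end{lem}

\begin{proof}
If $D$ is of toric type, then $\Delta_{\{D\}}=\Delta^p$. So $D$ meets a chart
for $\{D\}$, and (V1) follows from Lemma \ref{expansion}.

For (V2) we use a device from B.~Kostant's branching law \cite{Ko04}. Let $x$
be a point of the open orbit of $S$, with isotropy algebra $\mathfrak h$. We
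have $\mathfrak b+\mathfrak h=\mathfrak g$ and $\mathfrak b\cap\mathfrak
h\subset\mathfrak l$. Let $\alpha\in\Delta_\cF\setminus\Delta^p$, put
$n=\lambda_\alpha$ and choose $k\in\mathfrak h\cap(e_{-\alpha}+\mathfrak b)$.
For each $j$, the algebra $\mathfrak b$ preserves the span of the
$e_{-\alpha}^i\xi$ with $i\leq j$. Hence $e_{-\alpha}^{n+1}\xi=q(k)\xi$ for a
monic polynomial $q$ of degree $n+1$.

Write $\xi(x)=v\cdot x$ with $v\in\mathfrak u_P$, and evaluate at $x$. Lemma
\ref{singular} shows that $w=q(\ad k)v$ lies in $\mathfrak h$. Now $w$ is the
sum of $(\ad e_{-\alpha})^{n+1}v$ and of terms of height greater than that of
$\delta=\gamma-(n+1)\alpha$. If $\delta\in\Phi^u$, then $w$ lies in $\mathfrak
b$ and has a non-zero component along $e_\delta$, a contradiction. If
$\delta=0$, then $\gamma=\alpha$ and $n=0$. In that case $w\in\mathfrak
b\cap\mathfrak h$, and its component in $\mathfrak t$ is a non-zero multiple
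of $\alpha^\vee$. So $\alpha^\vee$ vanishes on $\Lambda$, whereas
$(\lambda-\gamma)_\alpha=-2$.
\end{proof}

Most of our vector fields come from the following construction.

\begin{lem}\label{prv}
Let $y=e_\gamma$ with $\gamma\in\Gamma$, or let $y\in\mathfrak t$ and
$\gamma=0$. Assume that $\mu=\lambda-\gamma$ lies in $\Lambda$, that $f_\mu$
has no pole along the colors moved by $\Delta_\cF$, and that $(\ad
e_\alpha)^{\mu_\alpha+1}y=0$ for all $\alpha\in\Delta_\cF$. Then there is a
field $\xi\in\cE(\gamma)$ with the following properties:
\begin{itemize}
\item $\xi$ has leading degree $\gamma$ if $\gamma\neq0$, and horizontal part
$-y|_\Lambda$ if $\gamma=0$;
\item in a chart for $\cF$, the degrees of $\xi$ lie in $\gamma+\mathbb
N\Delta_\cF$;
\item $\xi$ is regular along every $D\in\cF$ with $\la D,\mu\ra\geq0$.
\end{itemize}
\end{lem}

\begin{proof}
The function $f_\mu$ is regular on the open $M$-orbit of $Z$, so it generates
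a simple $M$-module $V$ of functions. By \cite[Theorem 2.1]{PRV67}, the
condition on $y$ is exactly the condition for $\mathfrak q\otimes V$ to
contain a highest weight vector of the form
$$y\otimes f_\mu+\sum e_{\gamma'}\otimes g_{\gamma'},\qquad
\gamma'\in\gamma+\mathbb N\Delta_\cF,\quad\gamma'\neq\gamma.$$
Send $y'\otimes g\in\mathfrak q\otimes V$ to the field $uz\mapsto
g(z)\,u\cdot(y'\cdot z)$ on $U_Q\times Z$. This map is $M$-equivariant and
takes its values in the $U_Q$-invariant fields, so we obtain an eigenfield
$\xi$. Evaluation on $S$ gives the first two properties.

The fields $uz\mapsto u\cdot(y'\cdot z)$ are regular, and tangent to the
$Q$-stable divisors. Along such a divisor $D$, the elements of $V$ have order
at least $\la D,\mu\ra$. This gives the third property, and also shows that
$\xi\in\cE(\gamma)$.
\end{proof}

\subsection{Comparing the charts}

The \emph{blocks} of $\cF$ are the singletons $\{D\}\subset\cF$ with $D$ of
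toric type and the sets $\cD(\alpha)$ with
$\alpha\in\Delta_\cF\setminus\Delta^p$. They cover $\cF$, and a root is
$\cF$-admissible if and only if no block excludes it. Say that
$\gamma\in\Gamma(\lambda)$ is \emph{liftable} if it has an $\cF$-regular lift
for every $\cF$ for which it is admissible.

\begin{lem}\label{glue}
Let $s$ be a symbol of degree $\gamma_0$ and let $\cF\subset\cB$. Assume the
following.

{\rm(i)} All elements $\gamma>\gamma_0$ of $\Gamma(\lambda)$ are liftable.

{\rm(ii)} For each block $I$ of $\cF$, the symbol $s$ has an $I$-regular lift.

{\rm(iii)} Let $\gamma\neq\gamma_0$ be in $\Gamma(\lambda)\cap(\gamma_0+\cC)$,
and let $I\neq J$ be minimal among the blocks of $\cF$ that exclude $\gamma$.
Then either $s$ has an $(I\cup J)$-regular lift, or $\Delta_{I\cup J}$
contains $\supp\gamma_0$ but not $\supp\gamma$.

Then $s$ has an $\cF$-regular lift.
\end{lem}

\begin{proof}
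For $\gamma>\gamma_0$, let $E_\gamma$ (resp. $E_\gamma^+$) be the space of
fields in $\cE(\gamma_0)$ with all degrees $\geq\gamma$ (resp. $>\gamma$). Say
that a field is $I$-regular modulo a space $E$ if it differs from an
$I$-regular eigenfield by an element of $E$. Assume that some lift $\xi$ of
$s$ is $I$-regular modulo $E_\gamma$ for all blocks $I$. By (ii), this holds
for the successor $\gamma$ of $\gamma_0$. We will find a lift with the same
property modulo $E_\gamma^+$, and the lemma will follow by induction.

We may assume that $E_\gamma=\C\zeta\oplus E_\gamma^+$ with $\zeta\neq0$. If
$\gamma$ is $I$-admissible, then by (i) the field $\xi+c\zeta$ is $I$-regular
modulo $E_\gamma^+$ for all $c\in\C$. If $I$ excludes $\gamma$, this holds for
exactly one value $c=c_I$, by Lemma \ref{necessary}. We must prove that the
$c_I$ are all equal. They are equal for nested blocks. So consider two minimal
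blocks $I$ and $J$, and put $\cF'=I\cup J$.

We first make the following observation.
\begin{itemize}
\item[$(*)$] Let $\theta\in\cE(\gamma_0)$ have all its degrees $>\gamma_0$. If
$\theta$ is $K$-regular modulo $E_\gamma$ for each block $K$ of $\cF'$, then it
is $\cF'$-regular modulo $E_\gamma$.
\end{itemize}
Indeed, suppose that the leading degree $\gamma'$ of $\theta$ is less than
$\gamma$. It is admissible for each $K$ by Lemma \ref{necessary}, hence for
$\cF'$. By (i) we can increase the leading degree by subtracting an
$\cF'$-regular element of $\cE(\gamma')\subset\cE(\gamma_0)$. Repeating this
proves $(*)$.

Suppose that $s$ has an $\cF'$-regular lift $\xi'$. Applying $(*)$ to
$\xi-\xi'$, we see that $\xi+c\zeta$ is $\cF'$-regular modulo $E^+_\gamma$ for
some $c$. Then $c_I=c=c_J$.

In the other case of (iii), use the decomposition \eqref{split} for $\cF'$.
Both components of $\xi$ are $K$-regular modulo $E_\gamma$ for each block $K$
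of $\cF'$. The degree $\gamma_0$ does not occur in $\xi^U$. So, by $(*)$, the
field $\xi^U+c\zeta$ is $\cF'$-regular modulo $E_\gamma^+$ for some $c$. On
the other hand, the projection $\theta\mapsto\theta^Z$ maps $E_\gamma$ into
$E_\gamma^+$. So $\xi^Z$ is both $I$-regular and $J$-regular modulo
$E_\gamma^+$. Adding the two components, we get $c_I=c=c_J$ again.
\end{proof}

Note that a minimal block excluding $\gamma$ is either a singleton of toric
type, or a set $\cD(\alpha)$ such that (V2) fails at $\alpha$. In the second
case (V1) holds for the divisors of toric type in the block, and
$\alpha\in\supp\gamma$.

\subsection{Vertical vector fields}

\begin{prop}\label{vertical}
Every element of $\Gamma(\lambda)$ is liftable.
\end{prop}

\begin{proof}
We argue by descending induction. Let $\gamma_0$ be $\cF$-admissible and put
$\mu=\lambda-\gamma_0$. For any simple root $\alpha$, the theory of
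$\mathfrak{sl}_2$ shows that
\begin{equation}\label{ordinary}
(\ad e_{-\alpha})^{\lambda_\alpha+1}e_{\gamma_0}=0\iff
\mu_\alpha\geq0\textrm{ and }(\ad e_\alpha)^{\mu_\alpha+1}e_{\gamma_0}=0.
\end{equation}
These conditions hold for $\alpha\in\Delta^p$. If they hold on all of
$\Delta_\cF$, then $f_\mu$ has no pole in $\cF$, by (V1) and Proposition
\ref{luna}(i). Lemma \ref{prv} then gives the required lift.

So assume that they fail for some $\alpha\in\Delta_\cF$. Put
$n=\lambda_\alpha$ and $\delta=\gamma_0-(n+1)\alpha$. By (V2) we are in one of
two cases:
\begin{itemize}
\item[(A)] $\gamma_0=\alpha$, $n=1$ and $\delta=-\alpha$. Then
$\alpha\perp\Delta^p$, because $\gamma_0\in\Gamma$.
\item[(B)] $\delta$ is a positive root of $L$. Then $\alpha$ is adjacent to a
root of $\Delta^p$.
\end{itemize}
In both cases $\supp\gamma_0\subset\Delta^p\cup\{\alpha\}$, so $\alpha$ is
unique. Moreover $\alpha$ is of type $(b)$ and has no partner. In case (B)
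this is clear. In case (A) we have $\mu_\alpha=-1$. This rules out type $(a)$
by (V1) and type $(a')$ by parity, and a partner $\alpha'$ would satisfy
$-1=\mu_{\alpha'}=\lambda_{\alpha'}$. Write $\cD(\alpha)=\{D\}$. By the first
paragraph, $\gamma_0$ has an $(\cF\setminus\{D\})$-regular lift.

We need an observation on case (B).
\begin{itemize}
\item[$(**)$] Suppose that $\delta+\tau$ is a root for some non-zero
$\tau\in\Lambda$. Then the simple factor containing $\delta$ is doubly laced,
$\delta+\tau$ is long, $\delta,\tau,\alpha,\gamma_0$ are short roots, $n=0$
and $\la\alpha,\delta^\vee\ra=-1$.
\end{itemize}
Indeed $\la\delta+\tau,\delta^\vee\ra=2$, which gives the assertions on
$\delta$, $\tau$ and $\delta+\tau$. Since $\delta-\alpha$ is not a root, we
have $n+1\leq-\delta_\alpha\leq1$. Finally, if $\alpha$ were long,
$\gamma_0+\delta=\alpha+2\delta$ would be a root, contradicting
$\gamma_0\in\Gamma$.

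\medskip
\emph{Step 1. There is an $\cF'$-regular lift if $\cF'=\{D\}$, or if
$\cF'=\{D,D'\}\subset\cF$ with $D'$ of toric type.}

Here $\Delta_{\cF'}=\Delta^p\cup\{\alpha\}$. In a chart for $\cF'$, take
$\xi=f_\mu\partial_{\gamma_0}$. It is regular along $D'$, so it suffices to
show that $\eta=e_{-\alpha}^{n+1}\xi$ vanishes. Like $\xi$, the field $\eta$
is tangent to the factor $Z$. The action of $\mathfrak g$ does not decrease
the order of a logarithmic vector field along a $G$-stable divisor. So, by
\eqref{cone}, each degree of $\eta$ is supported on $\Delta_{\cF'}$ and has
the form $\delta+\tau$ with $\tau\in\cC\cap\Lambda$.

Suppose that there is such a degree. In case (A), $\tau$ is $\alpha$ or
$2\alpha$, which is impossible as $\alpha$ is of type $(b)$. In case (B),
observation $(**)$ applies. Then $\tau$ is a positive root of $M$ orthogonal
to $\Delta^p$, hence is dominant for $M$. So is $\gamma_0$, because
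$(\gamma_0)_\alpha=1$. These two roots have the same length and lie in the
same simple factor of $M$, so they are equal. This contradicts
$\la\gamma_0,\delta^\vee\ra=1$. Thus $\eta=0$.

\medskip
\emph{Step 2. Lemma \ref{glue} applies.}

Its conditions (i) and (ii) now hold. So does (iii), unless the two blocks are
$\{D\}$ and $\cD(\beta)$, condition (V2) fails for $\gamma$ at both $\alpha$
and $\beta$, and
$$\{\alpha,\beta\}\subset\supp\gamma\subset
\Delta^p\cup\{\alpha,\beta,\beta'\},$$
where $\beta'$ is the partner of $\beta$ if there is one. Let us show that
this cannot happen. Note that $\gamma-(n+1)\alpha$ and $\gamma-\beta$ are
roots. If $\beta'$ exists, then $\beta$ and $\beta'$ are orthogonal to each
other and to $\Delta^p$, so those lying in $\supp\gamma$ are adjacent to
$\alpha$.

In case (A), the connectedness of $\supp\gamma$ therefore forces $\beta$ to be
adjacent to $\alpha$, whether or not $\beta'$ exists. This contradicts Lemma
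\ref{roots}(i).

In case (B), observation $(**)$ applies to $\tau=\gamma-\gamma_0$. So
$\gamma-\alpha$ is long and $\alpha$ is short. Hence $\gamma+\alpha$ is a root
and $\gamma_\alpha=0$. By Lemma \ref{roots}(ii), $\gamma+\beta$ is not a root,
so $\gamma_\beta>0$. A doubly laced diagram has no branch node, so
$\beta'\notin\supp\gamma$. Finally $\gamma$ is dominant for $L$ and
$\la\gamma,\delta^\vee\ra=1$, so $\gamma$ is positive on some simple coroot of
$L$. By Lemma \ref{roots}(iii), $\supp\gamma$ is of type $A$. But it carries
roots of two lengths, a contradiction.
\end{proof}

\subsection{Horizontal vector fields}

Let $U$ be a unipotent group with Lie algebra $\mathfrak u$.

\begin{lem}\label{lnd}
Let $U$ act rationally on an algebra $A$. A $U$-invariant derivation $\xi$
that is locally nilpotent on $A^U$ is locally nilpotent on $A$.
\end{lem}

\begin{proof}
Let $f\in A$. We use induction on the least $k$ with $\mathfrak u^kf=0$. For
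$m$ large, $\xi^m$ kills $\mathfrak uf$. Then $\xi^mf\in A^U$, so a further
power of $\xi$ kills it.
\end{proof}

\begin{prop}\label{hor-nec}
The horizontal part $h$ of a $\cB$-regular eigenfield $\xi$ lies in
$N_\lambda$.
\end{prop}

\begin{proof}
We may assume $h\neq0$, so that $\lambda\in\Lambda$. Suppose that $\la
D,\lambda\ra<0$. As $\lambda$ is dominant, $D$ is of toric type. Lemma
\ref{expansion}, in a chart for $\{D\}$, gives $\la D,\lambda\ra=-1$ and
$h\in\C^*\rho(D)$. Two such divisors would have the same image under $\rho$.
By Proposition \ref{luna}(iii) they would form a set $\cD(\alpha)$, and we
would get $\lambda_\alpha=-2$. So there is at most one such divisor, which we
call $D_0$.

Let $\cF$ be the set of colors $D$ with $\la D,\lambda\ra=0$. Then
$\Delta_\cF$ consists of the $\alpha$ with $\lambda_\alpha=0$ that do not move
$D_0$. The field $\xi^Z/f_\lambda$ is regular on the open $M$-orbit of $Z$ and
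is fixed by $B\cap M$, hence by $M$. By Theorem \ref{lst}, $h$ vanishes on
$\Sigma_\cF$.

It remains to rule out the existence of $\sigma\in\Sigma_\lambda$ with $\la
D_0,\sigma\ra<0$ whose support contains a root $\alpha$ moving $D_0$. Such a
$\sigma$ is not simple, so $\sigma_\alpha<0$ by Proposition \ref{luna}(iii).
Hence $\sigma=\alpha+\beta$ is of type $G_2$. As $\sigma_\beta>0$, the root
$\beta$ is not of type $(a)$. Take now $\cF=\cD(\alpha)\cup\cD(\beta)$. Then
$\lambda$ is orthogonal to $\Delta_\cF$, so $\xi^Z$ is an eigenvector of $M$.

Normalise $\xi$ so that $h=\rho(D_0)$, and choose a chart in which $D_0$ is
kept. Let $S_0\subset S$ be the affine toric variety defined by the ray of
$D_0$. The field $\xi^Z$ is regular on $U_{P\cap M}\times S_0$, and it is
locally nilpotent there by Lemma \ref{lnd}. Since $\xi^Zf_{-\lambda}=1$, we
get $\C(Z)=F(f_{-\lambda})$, where $F$ is the field of constants of $\xi^Z$.
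The valuation at infinity of this extension depends only on the line
$\C\xi^Z$, so it is $M$-invariant. Its restriction to $\Lambda$ is
$-\rho(D_0)$. As $\sigma$ is a spherical root of $Z$, we obtain $\la
D_0,\sigma\ra\geq0$, a contradiction.
\end{proof}

\begin{prop}\label{hor-suf}
Every non-zero $h\in N_\lambda$ has a $\cB$-regular lift.
\end{prop}

\begin{proof}
If $\lambda$ is a root, let $D_0$ be the divisor to which it is attached.
Otherwise the clauses on $D_0$ below are to be ignored.

\medskip
\emph{Step 1. If $h$ vanishes on $\Sigma_\cF$, there is an $\cF$-regular
lift.}

By Proposition \ref{luna}(iii), no root of $\Delta_\cF$ moves $D_0$. By
Theorem \ref{lst}(iii) applied to $Z$, the field $\partial_h$ of a chart for
$\cF$ is $M$-invariant. So $f_\lambda\partial_h$ is regular along the colors
moved by $\Delta_\cF$. It is regular along the other members of $\cF$ by Lemma
\ref{expansion}.

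By (R3) and Proposition \ref{luna}(iii), this step applies whenever $\lambda$
is orthogonal to $\Delta_\cF$ and no root of $\Delta_\cF$ moves $D_0$. In
particular it applies when $\Delta_\cF=\Delta^p$.

\medskip
\emph{Step 2. If all roots of $\Delta_\cF\setminus\Delta^p$ move the same set
$\cD(\beta)$ of colors, there is an $\cF$-regular lift.}

Suppose first that $\cD(\beta)=\{D_0,D_1\}$. In a chart for $\cF$ in which
$D_0$ is kept, the field $\xi=f_\lambda\partial_h$ is regular along all
members of $\cF$ other than $D_1$. It is tangent to $Z$, and $\beta$ is the
only root of $M$ in $\Phi^u$. So, in a chart with the same $Z$ in which $D_1$
is kept, we have $\xi=f_\lambda\partial_h+cf_{\lambda-\beta}\partial_\beta$.
As $\la D_1,\lambda\ra=\lambda_\beta+1\geq1=\la D_1,\beta\ra$, the field $\xi$
is regular along $D_1$ too.

Suppose next that $D_0\notin\cD(\beta)$. By Step 1 we may assume that
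$\lambda_\beta>0$ and that $h(\sigma)\neq0$ for some $\sigma\in\Sigma_\cF$.
Choose $y$ in the centre of $\mathfrak l$ with $-y|_\Lambda=h$. Lemma
\ref{prv} applies to $y$. It gives a lift $\xi$ that is regular along all
members of $\cF$, except perhaps $D_0$. An element of $\Lambda$ in the span of
$\Delta_\cF$ is determined by its pairing with $\beta^\vee$. So the non-zero
degrees $\gamma$ of $\xi$ are positive multiples of $\sigma$. Since $\la
D_0,\sigma\ra<0$, they satisfy $\la D_0,\lambda-\gamma\ra\geq0$, and Lemma
\ref{expansion} shows that $\xi$ is $\cF$-regular.

\medskip
\emph{Step 3. Lemma \ref{glue} applies with $\cF=\cB$.}

Its conditions (i) and (ii) hold by Proposition \ref{vertical} and the first
two steps. Let $\gamma\in\cC\cap\Lambda$, $I$ and $J$ be as in (iii), and
assume that $\supp\gamma\subset\Delta_{I\cup J}$. We must find an $(I\cup
J)$-regular lift.

Suppose that one of the two blocks is $\cD(\alpha)$ with $\alpha$ of type
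$(a)$. By minimality, (V1) holds for both of its colors, so
$\gamma_\alpha\leq\lambda_\alpha$. Since (V2) fails at $\alpha$, it follows
that $\gamma\neq\alpha$ and that
\begin{equation}\label{middle}
\gamma+\alpha\textrm{ and }\gamma-\alpha\textrm{ are roots.}
\end{equation}

Assume first that $I=\{D\}$ with $D$ of toric type. Then Step 2 applies,
unless $J=\cD(\alpha)$ with $\alpha$ of type $(a)$. We show that this case
does not occur. The support of $\gamma$ would consist of two or three roots of
type $(a)$, each moving two of the three divisors in $I\cup J$. If there are
three, we can write $\cD(\alpha_i)=\{D_j,D_k\}$ for $\{i,j,k\}=\{1,2,3\}$.
Then
$$\la\alpha_k,\alpha_i^\vee\ra=1+\la D_k,\alpha_k\ra
=\la\alpha_k,\alpha_j^\vee\ra.$$
So each of the three roots is adjacent to both of the others or to neither,
which is impossible in a connected Dynkin diagram. If there are two, then
\eqref{middle} gives $\gamma=j\alpha+\beta$, and the failure of (V2) gives
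$\lambda_\alpha+1\leq j$. Let $D_1$ be the color moved by both roots. The
other color of $J$ has value at least $-1$ on $\lambda$. So (V1) yields the
contradiction
$$j+1=\la D_1,\gamma\ra\leq\la D_1,\lambda\ra\leq\lambda_\alpha+1\leq j.$$

We are left with $I=\cD(\alpha)$ and $J=\cD(\beta)$, where (V2) fails at
$\alpha$ and at $\beta$. By \eqref{middle} and Lemma \ref{roots}(ii), at most
one of these roots is of type $(a)$. So $\Delta_{I\cup J}$ consists of
$\Delta^p$, of $\alpha$ and $\beta$, and of their partners. If
$\lambda_\alpha>0$, then Lemma \ref{roots}(i) shows that $\supp\gamma$ is
doubly laced and that $\gamma_\alpha,\gamma_\beta>0$. As $\gamma\in\Lambda$,
it is then dominant for its support, contradicting Lemma \ref{roots}(iii).
Hence $\lambda_\alpha=0$, and likewise $\lambda_\beta=0$.

Thus $\lambda$ is orthogonal to $\Delta_{I\cup J}$, and $\gamma$ is a
non-negative combination of elements of $\Sigma_\lambda$. By (R3) we get $\la
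D_0,\lambda-\gamma\ra<0$. The minimality of $I$ and $J$ now implies that
$D_0\notin I\cup J$, and Step 1 gives the lift.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Propositions \ref{hor-nec} and \ref{hor-suf}, the horizontal part maps the
space of $\cB$-regular eigenfields onto $N_\lambda$. The kernel consists of
the vertical ones, and its dimension is the number of leading degrees that
occur in it. By Lemma \ref{necessary} and Proposition \ref{vertical}, these
degrees are the $\cB$-admissible roots, {\it i.e.} the elements of
$\Gamma_\lambda$.
\end{proof}

\section{Applications to automorphism groups}

\subsection{Proof of Theorem \ref{complete}}

Let $X$ be complete. Then $0$ is the only element of $\Lambda$ that is
non-negative on all of $\cB$. So the spaces $N_\lambda$ contribute
$\Sigma^\perp$ in weight $0$, and one copy of $V(\mu)$ for each root $\mu$
attached to a divisor of toric type.

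Now consider the pairs $(\lambda,\gamma)$ with $\gamma\in\Gamma_\lambda$, and
put $\mu=\lambda-\gamma$. The pairs with $\mu=0$ depend only on $\Delta^p$. By
Theorem \ref{main} applied to $G/P^-$, they contribute
$H^0(G/P^-,T_{G/P^-})$.

If $\mu\neq0$, then $\mu$ is negative on some $D\in\cB$. By (V1), $D$ is a
color that is not of toric type. Let $\alpha$ move $D$, so that
$\mu_\alpha<0$. Let $p$ be the largest integer with $(\ad
e_{-\alpha})^pe_\gamma\neq0$. We have $\lambda_\alpha+1\leq\gamma_\alpha\leq
p$. By (V2), the weight $\gamma-(\lambda_\alpha+1)\alpha$ is $-\alpha$ or a
root of $L$. So it is the lowest weight of its $\alpha$-string, and
$$\lambda_\alpha+1=\gamma_\alpha=p.$$
It follows that $\mu_\alpha=-1$, so $\alpha$ is of type $(b)$. It also follows
that $e_\gamma$ is killed by $e_\alpha$. Hence $\gamma$ is the highest root of
the component of $\alpha$ in $\Delta^p\cup\{\alpha\}$. Either $\gamma=\alpha$,
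or the coefficient of $\alpha$ in $\gamma$ equals $\gamma_\alpha$. This
happens exactly for the diagrams of Definition \ref{root}(ii).

For $\beta\notin\Delta^p\cup\{\alpha\}$ we have
$\mu_\beta\geq\lambda_\beta\geq0$. So $\alpha$ has no partner, and $\mu$ is
non-negative on all other members of $\cB$. Thus $D$ is of linear type, $\mu$
is a root attached to $D$ and $\lambda=\widehat\mu$. Conversely, for such a
root, the pair $(\widehat\mu,\gamma_D)$ satisfies (V1) and (V2). This proves
the decomposition.

Finally, let $D$ be $G$-stable. The vector fields tangent to $D$ form a
$G$-submodule. By Lemma \ref{expansion}, a $B$-eigenvector lies outside this
submodule if and only if it is horizontal and its weight has value $-1$ on
$D$. Such a vector exists if and only if a root is attached to $D$. \qed

\subsection{Proof of Theorem \ref{affine}}

Let $X$ be affine and let $U$ be the unipotent radical of $B$. The algebra
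$\C[X]^U$ is spanned by the regular $f_\mu$, and their weights generate
$\Lambda$. A vertical eigenvector kills this algebra, so it is locally
nilpotent by Lemma \ref{lnd}. The dimension of the space of vertical
eigenvectors was found in the proof of Theorem \ref{main}.

Let $\xi$ be horizontal of weight $\lambda$, with horizontal part $h$. If
$\lambda$ is a root attached to a divisor $D$ of toric type, then $\xi f_\mu$
is a constant multiple of $\la D,\mu\ra f_{\mu+\lambda}$. So $\xi$ is locally
nilpotent on $\C[X]^U$, and hence on $\C[X]$. Otherwise $f_\lambda$ is
regular, by Proposition \ref{hor-nec}. Then some regular $f_\mu$ with
$h(\mu)\neq0$ divides its non-zero derivative, which is impossible for a
locally nilpotent derivation of a domain. All roots attached to divisors of
toric type occur, by Proposition \ref{hor-suf}. \qed

\subsection{Examples}

For compactifications of reductive groups the answer is especially close to
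the toric one. Let $K$ be a connected reductive group with centre $Z(K)$, and
let $X$ be a complete normal $K\times K$-equivariant embedding of $K$. We
identify $\Lambda$ with the weight lattice of $K$. The boundary divisors then
correspond to antidominant coweights $\nu_1,\dots,\nu_r$.

\begin{prop}
We have
$$\operatorname{Lie}\Aut(X)\simeq
\operatorname{Lie}\big((K\times K)/Z(K)\big)\oplus
\bigoplus_\mu\operatorname{End}V(\mu).$$
The sum runs over the dominant weights $\mu$ for which there is an index $i$
such that $\nu_i(\mu)=-1$, such that $\nu_j(\mu)\geq0$ for $j\neq i$, and such
that $\nu_i(\alpha)=0$ for every simple root $\alpha$ with $\mu_\alpha=0$.
\end{prop}

\begin{proof}
Here $\Delta^p=\emptyset$, and the spherical roots are positive multiples of
the simple roots of $K$. The colors give the simple coroots of $K$, and each
is moved by two partners. So no color is of toric or linear type, and we apply
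Theorem \ref{complete}.
\end{proof}

We end with two cases where the answer is known. The first illustrates the
colors of linear type, and the second illustrates condition (R3).

\begin{rem}
Let $X$ be the non-homogeneous smooth horospherical $G_2$-variety of Picard
number one. Then $P=B$, $\Sigma=\emptyset$ and $\Lambda=\mathbb
Z(\varpi_1-\varpi_2)$, and $\cB$ consists of two colors of linear type. With
$\alpha_1$ short, the weight $\varpi_2-\varpi_1+\alpha_1=\varpi_1$ is
dominant, while $\varpi_1-\varpi_2+\alpha_2$ is not. So
$\operatorname{Lie}\Aut(X)=\mathfrak g_2\oplus\C\oplus V(\varpi_1)$, as found
in \cite{Pa09}.
\end{rem}

\begin{rem}
Let $G=\operatorname{Sp}_{2n}\times\operatorname{SL}_3$, with $n\geq3$, act on
$X=\mathbb P(\C^{2n}\otimes\C^3)$. The members of $\cB$ have equations
$x_1,\dots,x_6$, of degrees $1,2,2,3,3,4$ and of weights
$$\varpi_1+\varpi'_1,\quad\varpi_2+\varpi_2',\quad\varpi_2',\quad\varpi_3,
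\quad\varpi_1,\quad\varpi_2+\varpi_1'.$$
The divisor of $x_4$ is of linear type and the others are of toric type. The
spherical roots are $\alpha_1,\alpha_2,\alpha_1',\alpha_2'$ and the weight
$\sigma$ of $x_4/x_5$. Conditions (R1) and (R2) are satisfied by the weights
of
$$x_2/x_3,\qquad x_1x_2/x_5,\qquad x_1^2x_2/x_6,\qquad x_1^3/x_5,\qquad
x_1x_3/x_5.$$
The last two violate (R3) at $\sigma$. The first three give the modules of
highest weights $\varpi_2$, $\varpi_2+\varpi_1'+\varpi_2'$ and
$2\varpi_1+\varpi_1'+\varpi_2'$. Together with $\mathfrak g$, these are
exactly the components of $\mathfrak{sl}_{6n}$.
\end{rem}

\end{document}
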